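\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem*{sthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\cc}{\twoheadrightarrow}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\Add}{\mathrm{Add}}

\begin{document}
\title[\null]{Chang's Conjecture at $\omega_3$ from a hypermeasurable cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that $\mathrm{GCH}+(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$ is consistent relative to a cardinal $\lambda$ that is $(\lambda+\omega+2)$-strong. The classical construction uses a huge cardinal, and Schindler's lower bound is $o(\lambda)=\lambda^{+\omega}$.
\end{abstract}
\maketitle

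\section{Introduction}

For infinite cardinals $\mu<\kappa$, Chang's Conjecture $(\kappa^+,\kappa)\cc(\mu^+,\mu)$ can be stated as follows:
\begin{quote}
For each $f:(\kappa^+)^{<\omega}\to\kappa^+$, some $x\subset\kappa^+$ closed under $f$ satisfies $|x|=\mu^+$ and $|x\cap\kappa|=\mu$.
\end{quote}
Silver obtained $(\omega_2,\omega_1)\cc(\omega_1,\omega)$ from an $\omega_1$-Erd\H{o}s cardinal (see \cite{km}), and this hypothesis is known to be optimal. For the next instance Kunen~\cite{ku} used much more.

\begin{sthm}[Kunen]
If there is a huge cardinal, then $(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$ holds in a forcing extension.
\end{sthm}

Kunen's technique was developed by Foreman~\cite{f}, Eskew--Hayut~\cite{eh} and Eskew--Shioya~\cite{es}. A reflection argument in \cite{eh} lowers the hypothesis slightly, though not to an almost huge cardinal (see \cite{e}). For recent related results from an extendible cardinal, see Fernandes~\cite{fe}. The lower bounds, due to Schindler~\cite{s1,s2}, lie far below all these hypotheses.

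\begin{sthm}[Schindler]
If $\mathrm{CH}$ and $(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$ hold, then some inner model has a cardinal $\lambda$ with $o(\lambda)\ge\lambda^{+\omega}$. If $2^{\omega_1}=\omega_2$ and $(\omega_4,\omega_3)\cc(\omega_3,\omega_2)$ hold, then some inner model has a strong cardinal.
\end{sthm}

Cox~\cite{c} gave a smaller lower bound without CH. The strength of $(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$ has been open since Kunen's work. In \cite{es} the principle is treated as one that needs Kunen's technique, and Adolf~\cite{a} examines what a proof of projective determinacy from it would require.

We show that Schindler's bound is nearly optimal. A cardinal $\lambda$ is $(\lambda+\omega+2)$-strong if it is the critical point of an elementary $j:V\to M$ with $V_{\lambda+\omega+2}\subset M$. Under GCH this is witnessed by an extender of length $\lambda^{+\omega+2}$. Let FA say that any $\omega_2$ dense subsets of $\Add(\omega_1,\omega_2)$ are met by a filter. A small forcing makes both CH and FA true (see \S2).

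\begin{thm}\label{main}
Assume $\mathrm{CH}$ and $\mathrm{FA}$. Suppose $\lambda$ is $(\lambda+\omega+2)$-strong, and put $\Omega=|V_{\lambda+\omega+1}|^+$. Let $\kappa$ be regular with $\omega_2\le\kappa<\lambda$, and let $G$ be $V$-generic for the Silver collapse $S(\kappa,\Omega)$. Then $L[G]$ has the same cardinals $\le\kappa$ as $V$ and satisfies $\Omega=\kappa^+$ and
$$(\kappa^+,\kappa)\cc(\omega_2,\omega_1).$$
If $\kappa=\omega_2$, then $L[G]$ also satisfies $\mathrm{GCH}$.
\end{thm}

\begin{cor}\label{cor}
Let $T$ be the theory $\mathrm{ZFC}+\mathrm{GCH}+(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$.
\begin{enumerate}
\item $T$ is consistent relative to a cardinal $\lambda$ that is $(\lambda+\omega+2)$-strong.
\item If $T$ is consistent, then it proves neither projective determinacy nor the existence of an inner model with a strong cardinal.
\item $\mathrm{ZFC}+\mathrm{GCH}+(\omega_4,\omega_3)\cc(\omega_3,\omega_2)$ proves that $T$ is consistent.
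\end{enumerate}
\end{cor}

Note that the model is $L[G]$ and not $V[G]$. It is a generic extension of the Chang-type model $L([\Omega]^{\le\kappa})$. Most of our work goes into finding a suitable elementary substructure of a level of that model (\S\S5--6). A master condition of Silver's kind then finishes the proof.

The substructure comes from a chain of extenders whose countable iterations are indistinguishable in infinitary logic (\S\S3--4). The idea that ultrapowers can be made to look alike by matching finite types of increasing depth is due to Gitik~\cite{g}. Mitchell~\cite{m} used Gitik's forcing and an extender of length $\lambda^{+\omega_1}$ to get indiscernibles for the Chang model, and his theorem is the closest precedent for Proposition~\ref{ind}. Our proof of that proposition uses no forcing. It is an induction on formulas in the style of Feferman and Vaught, and rests on a fixed point lemma of Kunen~\cite{ku2}.

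\section{Preliminaries}

General facts on large cardinals and forcing are taken from \cite{ka,cu}. For an embedding $j$ and a class $k$ we put $j(k)=\bigcup_\alpha j(k\cap V_\alpha)$.

We take $\Add(\omega_1,\gamma)$ to be the countable support product of $\gamma$ copies of the tree $\omega_1^{<\omega_1}$. Over a model of CH, $\Add(\omega_1,\omega_3)$ preserves CH and forces FA. Indeed, by the $\omega_2$-cc any $\omega_2$ subsets of $\Add(\omega_1,\omega_2)$ are added by boundedly many coordinates, and the next $\omega_2$ coordinates supply the filter.

The Silver collapse $S(\kappa,\Omega)$ consists of the functions $q$ of size $\le\kappa$ such that $\dom q\subset[\kappa,\Omega)\times\eta$ for some $\eta<\kappa$, and $q(\gamma,\nu)<\gamma$ throughout. It is ordered by reverse inclusion. For a generic $G$ we write $L[G]$ for $L[\bigcup G]$.

Let $j:V\to M$ have critical point $\lambda$, and let $N\subset j(V_\lambda)$ be transitive with $[N]^{\le\lambda}\subset N$. The function $E$ on $N$ given by
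$$E(a)=\{D\subset V_\lambda:a\in j(D)\}$$
is called a \emph{$\lambda$-extender}. Its ultrapower $j_E:V\to M_E$ satisfies $M_E=\{j_E(f)(a):a\in N,\ \dom f=V_\lambda\}$ and $M_E^\lambda\subset M_E$.

Let $\vec E=\langle E_\xi:\xi<\eta\rangle$ be a sequence of $\lambda$-extenders with $\eta<\omega_1$. Then $j_{\vec E}:V\to M_{\vec E}$ denotes the linear iteration that uses the image of $E_\xi$ at stage $\xi$. Recall that internal linear iterations of $V$ by such extenders are well-founded. For a concatenation we have $j_{\vec E\vec F}=j_{\vec E}\circ j_{\vec F}$, and the iteration map $M_{\vec E}\to M_{\vec E\vec F}$ is $j_{\vec E}(j_{\vec F})$.

For $\vec a\in\prod_\xi\dom E_\xi$ let $\vec a^*=\langle j_{\vec E|\xi}(a_\xi):\xi<\eta\rangle$. The $\xi$th entry lies in $j_{\vec E|(\xi+1)}(V_\lambda)$, which the rest of the iteration fixes pointwise. A \emph{term} is a function $f$ with domain $V_\lambda^s$ for some finite $s\subset\eta$. We abbreviate $j_{\vec E}(f)(\vec a^*|s)$ to $j_{\vec E}(f)(\vec a^*)$. We use four routine facts.

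\begin{itemize}
\item[(F1)] Each member of $M_{\vec E}$ has the form $j_{\vec E}(f)(\vec a^*)$. Countably many members can be represented with the same $\vec a$.
\item[(F2)] $\{D\subset V_\lambda^s:\vec a^*|s\in j_{\vec E}(D)\}$ is the Fubini product of the $E_\xi(a_\xi)$, $\xi\in s$.
\item[(F3)] $M_{\vec E}$ is \emph{almost $\lambda$-closed}: it includes $V_{\lambda+1}$, and each of its subsets of size $\le\lambda$ is a union of countably many of its members.
\item[(F4)] If $W$ is an almost $\lambda$-closed inner model of ZFC and $\vec E\in W$, then the embedding computed from $\vec E$ in $W$ is $j_{\vec E}|W$.
\end{itemize}

The first two follow by induction on $\eta$, using $M_E^\lambda\subset M_E$. For (F3), sort the given elements by the finite set $s$. The elements with the same $s$ are recovered in $M_{\vec E}$ from the images of a $\lambda$-sequence of terms and of finitely many $\lambda$-sequences of $a$'s. For (F4), note that by countable completeness a term with values in $W$ agrees almost everywhere with a term in $W$.

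The next two lemmas adapt arguments of Kunen~\cite{ku2}.

\begin{lem}\label{comm}
Let $\vec E$ and $\vec F$ be countable sequences of $\lambda$-extenders and $\mu$-extenders respectively, with $\vec E\in V_\mu$. Put $i=j_{\vec E}$ and $k=j_{\vec F}$. Then $k(i)=i|M_{\vec F}$ and $i(k)=k|M_{\vec E}$.
\end{lem}

\begin{proof}
The first equation follows from $k(\vec E)=\vec E$, (F3) and (F4). Let $y=i(f)(\vec a^*)$. Since $k$ fixes $\vec a^*$ and $k(f)=k\circ f$, we get
$$k(y)=k(i)(k(f))(\vec a^*)=i(k\circ f)(\vec a^*)=i(k)(y).\qedhere$$
\end{proof}

\begin{lem}\label{fix}
Let $E$ be a $\lambda$-extender and $\vec F\in\dom E$ a countable sequence of $\lambda$-extenders. Then $j_{\vec F}(j_E(\rho))=j_E(\rho)$ for every ordinal $\rho$.
\end{lem}

\begin{proof}
Suppose not. By (F4), $M_E$ sees that $j_{\vec F}$ moves $j_E(\rho)$. So for unboundedly many $\mu<\lambda$ there is in $V_\lambda$ a countable sequence of $\mu$-extenders whose embedding moves $\rho$. Choose such embeddings $i_0,i_1,\dots$ so that the sequence for $i_n$ has rank below the critical point of $i_{n+1}$. Consider the linear iteration whose $n$th map is $(i_0\circ\cdots\circ i_{n-1})(i_n)$. By Lemma~\ref{comm} this map agrees with $i_n$ on the ordinals, so it moves $\rho$. Hence the direct limit is ill-founded, which is impossible.
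\end{proof}

\section{Products of words}

This section compares iterations by means of infinitary formulas.

A \emph{formula} is built from atomic formulas $(v_1,\dots,v_n)\in R$ by negations, disjunctions $\bigvee\Phi$ of sets of formulas, and quantifiers $(\exists v_0,v_1,\ldots\in D)$ of length $\omega$. Here $R$ and $D$ are arbitrary sets. Variables are hereditarily countable objects, a formula has countably many free variables, and the variables $x_\xi$ $(\xi<\omega_1)$ are never bound. The \emph{rank} of a formula is that of its syntax tree. Substituting constants, or set functions of finitely many $x_\xi$, for free variables changes only the atomic subformulas, so it preserves rank.

Truth of formulas is evaluated in $V$. It is absolute for countably closed inner models. In particular, the quantifiers of $j_{\vec E}(\varphi)$ range over all $\omega$-sequences from the indicated sets, including those outside $M_{\vec E}$.

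A \emph{word} is a sequence $p=\langle(E_\xi,a_\xi):\xi<\eta\rangle$, where $\eta<\omega_1$, each $E_\xi$ is a $\lambda$-extender and $a_\xi\in\dom E_\xi$. Write $j_p=j_{\vec E}$ and $p^*=\vec a^*$. If the free variables of $\varphi$ are among the $x_\xi$ with $\xi<\eta$, define
$$p\models\varphi\iff j_p(\varphi)[p^*]\text{ is true}.$$
This relation is first-order definable, uniformly in $\lambda$.

For a concatenation $pq$, the sequence $(pq)^*$ is $p^*$ followed by $j_p(q^*)$. Let $\varphi^q=j_q(\varphi)[\,\cdot\,,q^*]$ be the result of substituting $q^*$ for the variables that belong to $q$. Then
\begin{equation}\label{cat}
pq\models\varphi\iff p\models\varphi^q.
\end{equation}

An \emph{expansion} of $p$ is a word of the form $\langle(E_\xi,(a_\xi,b_\xi)):\xi<\eta\rangle$. Let $\varphi$ be $(\exists\vec v\in D)\psi$. An \emph{instance} of $\varphi$ is obtained from $\psi$ by simultaneously replacing each $x_\xi$ by its first coordinate and each $v_n$ by $f_n(\vec x)$, where the $f_n$ are terms with values in $D$. By (F1),
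\begin{equation}\label{inst}
p\models\varphi\iff\text{some expansion of $p$ satisfies some instance of $\varphi$}.
\end{equation}

Call $p$ a \emph{tower} if $E_\zeta\in\dom E_\xi$ whenever $\zeta<\xi$. In that case $p|\xi\in\dom E_\xi$. A \emph{block} is a tower of successor length.

\begin{lem}\label{tail}
Let $p$ be a block, and let $q,q'$ be words of equal length that satisfy the same formulas of rank $<\rho$. If $\Phi$ is a set of formulas of rank $<\rho$, then
$$\textstyle p\models\bigvee_{\varphi\in\Phi}\varphi^q\iff p\models\bigvee_{\varphi\in\Phi}\varphi^{q'}.$$
\end{lem}

\begin{proof}
Write $p=r(E,a)$, and put $i=j_r$, $j=j_E$, $M=M_E$ and $k=j(j_q)$. Then $j_p=i\circ j$, and the left side says that
\begin{equation}\label{disj}
i(k)(\psi)[p^*,i(j(q^*))]
\end{equation}
is true for some $\psi\in j_p(\Phi)$.

By (F4), $i|M$ is internal to $M$. Hence $p^*$, the function $e=i|j(V_\lambda)$ and every $\psi\in j_p(\Phi)$ belong to $M$. Let $\psi^\circ\in M$ be the formula $\psi[p^*,e(x_0),e(x_1),\dots]$, with one variable for each letter of $q$. By Lemma~\ref{fix} its rank is less than $i(j(\rho))=j(\rho)$. That lemma also gives $j_p(\lambda)=j(\lambda)$, so $p^*\in j(V_\lambda)$.

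In $M$, $k$ is the embedding of the word $j(q)$, whose extenders have critical point $j(\lambda)$, and $r\in V_{j(\lambda)}$. So $k$ fixes $p^*$, and Lemma~\ref{comm} in $M$ gives $k(e)=i|k(j(V_\lambda))$ and $k(\psi)=i(k)(\psi)$. Thus \eqref{disj} is equivalent to $k(\psi^\circ)[j(q^*)]$. As $M$ is countably closed, this means that $j(q)\models\psi^\circ$ holds in $M$.

The same analysis applies to $q'$, with the same formulas $\psi^\circ$. By elementarity, $j(q)$ and $j(q')$ satisfy in $M$ the same formulas of rank $<j(\rho)$.
\end{proof}

Define equivalence relations $\equiv_n$ on words. Let $p\equiv_0p'$ if $p$ and $p'$ have the same length and satisfy the same formulas. Let $p\equiv_{n+1}p'$ if $p\equiv_np'$ and each expansion of either word is $\equiv_n$ to an expansion of the other.

\begin{lem}\label{fin}
If $p\equiv_np'$, then $pq\equiv_np'q$. If $p$ is a block and $q\equiv_nq'$, then $pq\equiv_npq'$.
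\end{lem}

\begin{proof}
For $n=0$ use \eqref{cat}, together with Lemma~\ref{tail} for a singleton $\Phi$. The rest is an induction on $n$, since expansions of blocks are blocks.
\end{proof}

\begin{prop}\label{prod}
Suppose $p=p_0p_1\cdots$ is a tower and each $p_m$ has successor length. Let $p'=p'_0p'_1\cdots$ be a word with $p_m\equiv_{n_m}p'_m$ for all $m$, where $n_m\to\infty$. Then $p\equiv_np'$ for $n=\min_mn_m$.
\end{prop}

\begin{proof}
It suffices to prove $p\equiv_0p'$ for all such pairs. The general case then follows by induction on $n$, as an expansion can be matched factor by factor.

Put $P_m=p_0\cdots p_m$ and $Q_m=p_{m+1}p_{m+2}\cdots$, and define $P'_m$, $Q'_m$ likewise. Each $P_m$ is a block, so $P_m\equiv_0P'_m$ by Lemma~\ref{fin}. We show by induction on the rank of $\varphi$, for all pairs at once, that $p\models\varphi$ iff $p'\models\varphi$.

If $\varphi$ is atomic, its variables belong to some $P_m$. Then $p\models\varphi$ iff $P_m\models\varphi$, and likewise for $p'$. Negation is trivial.

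Let $\varphi=\bigvee\Phi$. Every member of $j_p(\Phi)$ is the image of a member of some $j_{P_m}(\Phi)$ under the iteration map $j_{P_m}(j_{Q_m})$. Therefore
$$\textstyle p\models\varphi\iff P_m\models\bigvee_{\psi\in\Phi}\psi^{Q_m}\text{ for some }m,$$
and likewise for $p'$. The induction hypothesis applies to the pair $Q_m,Q'_m$. So Lemma~\ref{tail} lets us replace $Q_m$ by $Q'_m$ on the right. We may then replace $P_m$ by $P'_m$.

Finally let $\varphi=(\exists\vec v\in D)\psi$. Take $m$ with $n_l\ge1$ for all $l>m$. By Lemma~\ref{fin}, $p'\equiv_0P_mQ'_m$. Replacing $p'$ by this word, we may assume that $n_l\ge1$ for all $l$. Now any expansion of $p$ or of $p'$ can be matched by an expansion of the other so that their $l$th factors are $\equiv_{n_l-1}$ for all $l$. By the induction hypothesis the two expansions satisfy the same instances of $\varphi$. Apply \eqref{inst}.
\end{proof}

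\section{Indiscernible extenders}

From now on $\lambda$, $\Omega$ and $\kappa$ are as in Theorem~\ref{main}, and $j:V\to M$ witnesses the strength of $\lambda$. Here we extract from $j$ a chain of extenders to which Proposition~\ref{prod} applies.

Put $\delta=|V_{\lambda+\omega+1}|$, so that $\delta^\lambda=\delta$ and $\Omega=\delta^+$. Members of $H(\Omega)$ are coded in $V_{\lambda+\omega+2}$. Hence $H(\Omega)=j(F)(\lambda)$, where $F(\mu)=H(|V_{\mu+\omega+1}|^+)$ for $\mu<\lambda$. Let $E$ be the extender with domain $H(\Omega)$ derived from $j$.

Fix a continuous chain $\langle N_\theta:\theta<\Omega\rangle$ of elementary substructures of $(H(\Omega),\in,E)$ of size $\delta$, with $V_{\lambda+\omega+1}\cup\{V_{\lambda+\omega+1}\}\subset N_0$ and $N_\theta\in N_{\theta+1}$. Each $N_\theta$ is transitive. The set
$$C=\{\theta<\Omega:\cf\theta>\lambda\text{ and }N_\theta\cap\Omega=\theta\}$$
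is stationary. For $\theta\in C$ we have $[N_\theta]^{\le\lambda}\subset N_\theta$, because $\delta^\lambda=\delta$. So $E_\theta=E|N_\theta$ is a $\lambda$-extender, and $E_\sigma\in N_\theta$ for $\sigma\in C\cap\theta$.

For a countable $u\subset C$ let $j_u:V\to M_u$ be the iteration given by $\langle E_\theta:\theta\in u\rangle$. We write $j_\theta$ and $M_\theta$ when $u=\{\theta\}$. Counting terms shows that $j_u$ fixes $\Omega$, as well as every strong limit cardinal above $\Omega$ of cofinality $>\lambda$.

\begin{lem}\label{N}
$N_\theta=j_\theta(F)(\lambda)$ for every $\theta\in C$.
\end{lem}

\begin{proof}
$M_\theta$ is the transitive collapse of $\{j(f)(a):a\in N_\theta,\ \dom f=V_\lambda\}$. If $b=j(f)(a)$ lies in $H(\Omega)$, we may take $f:V_\lambda\to V_\lambda$. Then $b$ is the unique element for which the graph of $f$ belongs to $E((a,b))$, so $b\in N_\theta$. Thus the hull meets $H(\Omega)$ in the transitive set $N_\theta$, and $H(\Omega)=j(F)(\lambda)$ collapses to $N_\theta$.
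\end{proof}

If $\langle\theta_\xi:\xi<\eta\rangle$ enumerates $u$ and $a_\xi\in N_{\theta_\xi}$, let $(u,\vec a)$ denote the tower $\langle(E_{\theta_\xi},a_\xi):\xi<\eta\rangle$.

\begin{prop}\label{ind}
If $(u,\vec a)$ and $(u',\vec a)$ are both defined, then $(u,\vec a)\equiv_n(u',\vec a)$ for all $n$.
\end{prop}

\begin{proof}
For a word $r\in H(\Omega)$ and $a\in H(\Omega)$ define $t_0(r,a)=E((r,a))$ and
$$t_{n+1}(r,a)=\bigl(t_n(r,a),\ \{t_n(\bar r,(a,b)):\bar r\text{ is an expansion of }r,\ b\in H(\Omega)\}\bigr).$$
Each $t_n$ is given by a definition over $(H(\Omega),\in,E)$, and its values lie in $V_{\lambda+\omega}$. We claim that if $\theta,\theta'\in C$, $(r,a)\in N_\theta$, $(r',a')\in N_{\theta'}$ and $t_n(r,a)=t_n(r',a')$, then
$$r(E_\theta,a)\equiv_nr'(E_{\theta'},a').$$

By \eqref{cat} and (F4), $r(E_\theta,a)\models\varphi$ iff $r\models j_\theta(\varphi)[\,\cdot\,,a]$ holds in $M_\theta$. By \L o\'s's theorem this depends only on $\varphi$ and $E((r,a))$. That measure also determines the length of $r$. This proves the claim for $n=0$.

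For the step from $n$ to $n+1$, let $\bar r(E_\theta,(a,b))$ be an expansion of $r(E_\theta,a)$. Then $\bar r,b\in N_\theta$. The value $t_n(\bar r,(a,b))$ belongs to $N_{\theta'}$, and it equals $t_n(\bar r',(a',b'))$ for some $b'$ and some expansion $\bar r'$ of $r'$. By elementarity these can be found in $N_{\theta'}$. The claim follows by induction and symmetry.

We now use induction on the length $\eta$ of $\vec a$. If $\eta$ is a limit, cut it into $\omega$ intervals of successor length, and apply Proposition~\ref{prod} with $n_m=n+m$. If $\eta$ is a successor, write the two towers as $r(E_\theta,a)$ and $r'(E_{\theta'},a)$, say with $\theta\le\theta'$. Then
$$r(E_\theta,a)\equiv_nr(E_{\theta'},a)\equiv_nr'(E_{\theta'},a)$$
by the claim, the induction hypothesis and Lemma~\ref{fin}.
\end{proof}

\section{A directed system of hulls}

We next attach a hull $Y_u\subset M_u$ of size $\omega_1$ to each countable subset $u$ of a set of order type $\omega_2$. The aim is to show that their small sets of ordinals increase with $u$.

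Let $\beta>\Omega$ be a strong limit cardinal of cofinality $>\lambda$, and let $\chi=(2^\beta)^+$. Let $\mathcal H$ be $(H(\chi),\in)$ expanded by a well-ordering and by constants for $\kappa$, $\lambda$, $\beta$, $E$ and $\langle N_\theta:\theta<\Omega\rangle$.

For each $\theta\in C$ that is a limit point of $C$, use CH to choose a countably closed $Z_\theta\prec\mathcal H$ of size $\omega_1$ with $\theta\in Z_\theta$. Then $Z_\theta\cap N_\theta\in N_\theta$. By Fodor's lemma there are a stationary set $S$ of such $\theta$ and a set $B$ with
$$Z_\theta\cap N_\theta=B\quad\text{for all }\theta\in S.$$
Put $Y=\bigcap_{\theta\in S}Z_\theta$. Then $Y\prec\mathcal H$ is countably closed, has size $\omega_1$, and satisfies $Y\cap\bigcup_{\theta<\Omega}N_\theta=B$. Let $U$ consist of the first $\omega_2$ members of $S$. Note that $Y\cap\Omega\subset\min U$.

For a countable $u\subset U$ of order type $\eta$ and a set $Z$ let
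$$Z[u]=\{j_u(f)(\vec a^*):f\in Z\text{ is a term and }\vec a\in B^\eta\},$$
and put $Y_u=Y[u]$. By \L o\'s's theorem $Y_u\prec j_u(H(\chi))$. Also $B\cup\{\Omega\}\subset Y_u$. Write $u<w$ if every member of $u$ is below every member of $w$. In that case $j_{u\cup w}=j_u\circ j_w$. Separating the arguments of a term that belong to $u$ from those that belong to $w$, we get
\begin{equation}\label{split}
Y_{u\cup w}=Y_w[u].
\end{equation}

\begin{lem}\label{low}
Let $w\subset U$ be countable with least element $\theta$. Then $N_\theta\in Y_w$, $Y_w\cap N_\theta=B$ and $Y_w\cap\mathcal P(N_\theta)\subset Z_\theta$.
\end{lem}

\begin{proof}
Let $w'=w-\{\theta\}$. By (F2), a subset of $V_\lambda$ of the form $j_{w'}(f)(\vec a^*)$ is determined by $f$ and finitely many measures $E(a_\xi)$. Hence $Y_{w'}\cap V_{\lambda+1}\subset Y$.

By \eqref{split}, a member of $Y_w\cap j_\theta(V_\lambda)$ has the form $j_\theta(g)(a)$ with $a\in B$ and $g\in Y_{w'}$. We may take $g:V_\lambda\to V_\lambda$, so that $g\in Y$. Thus $Y_w\cap j_\theta(V_\lambda)\subset Z_\theta$.

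By Lemma~\ref{N}, $N_\theta=j_w(F)(\lambda)\in Y_w$. The elements of $N_\theta$, and its subsets in $M_w\subset M_\theta$, all lie in $j_\theta(V_\lambda)$. Since $Z_\theta\cap N_\theta=B$, the lemma follows.
\end{proof}

Let $\mathcal G$ be the set of partial functions from $V_\lambda$ to $\Omega$.

\begin{lem}\label{gap}
If $v<w$ are countable subsets of $U$, then $Y_w\cap\mathcal G\subset Y_{v\cup w}$.
\end{lem}

\begin{proof}
We may assume $v\ne\emptyset$. Let $\theta=\min w$, or $\theta=\Omega$ if $w$ is empty. For $\sigma\in C$ and a nonempty countable $z\subset C-\sigma$ define an elementary map
$$k_{\sigma z}:M_\sigma\to M_z,\qquad j_\sigma(f)(a)\mapsto j_z(f)(a)\quad(a\in N_\sigma).$$
It fixes $V_{\lambda+1}$ pointwise. If $\tau=\min z$, then $k_{\sigma z}=k_{\tau z}\circ k_{\sigma\{\tau\}}$, and $k_{\tau z}$ is an iteration map.

We claim that for each ordinal $\gamma$ and all sufficiently large $\sigma\in C\cap\theta$, every $k_{\sigma z}$ with $z\subset\theta$ fixes $\gamma$. We treat the two factors in turn.

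Let $k_\sigma:M_\sigma\to M$ be the factor map. For $\sigma\le\tau$ we have $k_\sigma=k_\tau\circ k_{\sigma\{\tau\}}$, so $k_\sigma(\gamma)$ is nonincreasing in $\sigma$. It is therefore constant on a final segment of $C\cap\theta$, and there $k_{\sigma\{\tau\}}(\gamma)=\gamma$.

Suppose the iteration maps fail to fix $\gamma$ on any final segment. Choose $z_0<z_1<\cdots$ below $\theta$ such that $k_{\tau_nz_n}$ moves $\gamma$, where $\tau_n=\min z_n$. The iteration along $\bigcup_nz_n$ contains the disjoint segments $j_{z_0\cup\dots\cup z_{n-1}}(k_{\tau_nz_n})$. By Lemma~\ref{comm} in $M_{\tau_n}$, each of them moves $\gamma$. This contradicts well-foundedness and proves the claim.

Let $g\in Y_w\cap\mathcal G$. Since $\cf\theta>\lambda$, there is $\sigma\in C\cap\theta$ such that every $k_{\sigma z}$ with $z\subset\theta$ fixes $\ran g$ pointwise, and hence fixes $g$. Take the least such $\sigma$.

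We check that $\sigma\in B$. If $w$ is empty, then $\sigma$ is definable in $\mathcal H$ from $g\in Y$. Otherwise work in $M_w$, and let $R$ be the set of pairs $(D,\vec D)\in N_\theta$ such that $D$ is an extender, $\vec D$ is a countable sequence of extenders with $D\subset D_0$, and the map $j_D(f)(a)\mapsto j_{\vec D}(f)(a)$ fixes $\ran g$ pointwise. Then $R\in Y_w$, so $R\in Z_\theta$ by Lemma~\ref{low}. By (F3) and (F4), $M_w$ computes these maps correctly on the ordinals. Hence $\sigma$ is definable in $\mathcal H$ from $R$ and $\theta$, and $\sigma\in Z_\theta\cap\theta\subset B$.

It follows that $E_\sigma\in B\subset Y_w$. In $M_w$ the ultrapower by $E_\sigma$ is closed under $\lambda$-sequences, so it contains $g$. By elementarity and (F4), $g=j_\sigma(h)(c)$ for some $h\in Y_w$ and $c\in Y_w\cap N_\sigma\subset B$. Since $\sigma<\min U$, we conclude that
$$g=k_{\sigma v}(g)=j_v(h)(c)\in Y_w[v]=Y_{v\cup w}.\qedhere$$
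\end{proof}

\begin{prop}\label{mono}
If $u\subset u'$ are countable subsets of $U$, then $Y_u\cap\mathcal G\subset Y_{u'}$.
\end{prop}

\begin{proof}
We first note that for $\sigma<\tau$ in a countable $z\subset C$,
\begin{equation}\label{same}
\text{the iteration map }M_{z\cap(\sigma+1)}\to M_{z\cap(\tau+1)}\text{ agrees with }j_\sigma(j_\tau)\text{ on the ordinals.}
\end{equation}
Indeed, this map is $j_{z\cap\sigma}(j_\sigma(j_{z\cap(\sigma,\tau)}\circ j_\tau))$. On the ordinals we may drop $j_{z\cap(\sigma,\tau)}$ by Lemma~\ref{fix}, and then $j_{z\cap\sigma}$ by Lemma~\ref{comm} in $M_\sigma$.

We prove by induction on the order type of $u'$ that $Y_{u\cup w}\cap\mathcal G\subset Y_{u'\cup w}$ for all $u\subset u'$ and all countable $w\subset U$ with $u'<w$. Assume $u'\ne\emptyset$. By \eqref{split}, a member of the left side is $g=j_u(f)(\vec a^*)$, with $f\in Y_w$ and $\vec a$ from $B$. We may assume that $f$ has values in $\mathcal G$. Then $f$ is coded by the member $(x,y)\mapsto f(x)(y)$ of $\mathcal G$.

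Suppose first that the set $v$ of members of $u'$ above all of $u$ is nonempty. By Lemma~\ref{gap}, $f\in Y_{v\cup w}$, so $g\in Y_{u\cup v\cup w}$. Apply the induction hypothesis to $u\subset u'-v$ and $v\cup w$.

If $u$ and $u'$ have the same largest element, move it into $w$ and apply the induction hypothesis.

In the remaining case $u$ is cofinal in $u'$ and has no largest element. Take $\sigma\in u$ such that the arguments of $f$ belong to $u_0=u\cap(\sigma+1)$, and put $u'_0=u'\cap(\sigma+1)$. Let $l:M_{u_0}\to M_u$ and $l':M_{u'_0}\to M_{u'}$ be the iteration maps. By \eqref{same}, the ordinals of $M_u$ and of $M_{u'}$ are the direct limit of one and the same system indexed by $u$. So $l$ and $l'$ agree on the ordinals. Now $g=l(g_0)$ for some $g_0\in Y_w[u_0]\cap\mathcal G$. By the induction hypothesis $g_0\in Y_w[u'_0]$. Both maps fix $V_{\lambda+1}$ pointwise, so $g=l'(g_0)\in Y_w[u']$.
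\end{proof}

Put $A=[\Omega]^{\le\kappa}$. Passing to increasing enumerations, we see that $Y_u\cap A$ increases with $u$.

\begin{lem}\label{cut}
Let $\theta\in U$ and let $u\subset U$ be countable.
\begin{enumerate}
\item $Y_u\cap[\theta]^{\le\kappa}\subset Y_{u\cap\theta}$.
\item If $u\subset\theta$, then $Y_u\cap\Omega\subset\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume $\theta\in u$. Let $w=u-\theta$. By \eqref{split}, a member of the left side is $j_{u\cap\theta}(f)(\vec a^*)$ with $f\in Y_w$ and $\vec a$ from $B$. As $\theta\in Y_w$, we may assume that $f$ has values in $[\theta]^{\le\kappa}$. Then $f\in N_\theta$, so $f\in B\subset Y$ by Lemma~\ref{low}.

(2) Each member of $Y_u\cap\Omega$ is below $j_u(\gamma)$ for some $\gamma\in Y\cap\Omega\subset\theta$. This ordinal is definable in $H(\Omega)$ from $\gamma$ and $\langle E_\tau:\tau\in u\rangle$, so it lies in $N_\theta$.
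\end{proof}

\section{A substructure of the Chang model}

In this section the hulls are assembled into an elementary substructure of $L_\beta(A)$. Here $L_0(A)$ is the transitive set $\Omega\cup A$.

For a countable $u\subset C$ we have $j_u(A)=A\cap M_u$. By (F3), $A$ is the set of countable unions of members of $j_u(A)$. This lets the formulas of \S3 describe $L_\beta(A)$ in every $M_u$.

\begin{lem}\label{trans}
Let $\psi(y_1,\dots,y_m)$ be a first-order formula with parameters $\kappa$ and $\Omega$. There is a formula $\hat\psi\in Y$ such that for all countable $u\subset C$ and all $\vec v^{\,1},\dots,\vec v^{\,m}\in j_u(A)^\omega$,
$$\textstyle j_u(\hat\psi)[\vec v^{\,1},\dots,\vec v^{\,m}]\text{ is true}\iff L_\beta(A)\models\psi(\bigcup_nv^1_n,\dots,\bigcup_nv^m_n).$$
\end{lem}

\begin{proof}
Every member of $L_\beta(A)$ is the value of a constructible name at finitely many members of $A$. Such a name is a finite object made of first-order formulas and ordinals $<\beta$. The usual recursion on levels for ramified languages turns ``$L_\beta(A)\models\psi(\vec y)$'' into an equivalent formula $\psi'$ of $L_{\infty\omega}$, whose variables range over $A$ and whose atomic formulas are ``$\gamma\in y$'' for $\gamma<\Omega$. In this recursion an existential quantifier over a level becomes a disjunction over the names of that level, followed by finitely many quantifiers over $A$. The recursion is absolute and uses only the parameters $\kappa$, $\Omega$ and $\beta$. Hence $j_u(\psi')=\psi'$.

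To get $\hat\psi$, replace each variable $y$ of $\psi'$ by a sequence $\vec v$ of variables, $\exists y$ by $(\exists\vec v\in A)$, and ``$\gamma\in y$'' by $\bigvee_n(v_n\in\{z\in A:\gamma\in z\})$. Then $j_u(\hat\psi)$ is obtained from $\psi'$ in the same way, with $j_u(A)$ in place of $A$. Since the countable unions of members of $j_u(A)$ make up $A$, it has the stated meaning.
\end{proof}

\begin{prop}\label{sub}
Let $\langle\theta_i:i<\omega_2\rangle$ enumerate $U$ in increasing order. There is $X\prec L_\beta(A)$ of size $\omega_2$, with $\omega_1\cup\{\kappa,\Omega\}\subset X$, such that:
\begin{enumerate}
\item $X\cap A$ is closed under countable unions;
\item $U$ is a cofinal subset of $X\cap\Omega$, and $|X\cap[\theta_i]^{\le\kappa}|=\omega_1$ for all $i$;
\item if $\cf i=\omega_1$, then $X\cap\theta_i\subset\sup_{k<i}\theta_k$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X_0$ be the set of countable unions of members of $\bigcup_u(Y_u\cap A)$, where $u$ ranges over the countable subsets of $U$. We claim that if $\vec y$ is a finite tuple from $X_0$ and $L_\beta(A)\models(\exists y\in A)\psi(\vec y,y)$, then there is a witness in $X_0$.

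By Proposition~\ref{mono}, there is a single $u$ such that each entry of $\vec y$ is a countable union of members of $Y_u\cap A$. Let $\eta$ be its order type. As $Y$ and $B$ are countably closed, these members are represented by one $\vec a\in B^\eta$ and a sequence in $Y$ of terms with values in $A$. Substitute these terms for the variables of $\hat\psi$ that correspond to $\vec y$, and apply $(\exists\vec v\in A)$ to the remaining ones. This gives a formula $\varphi\in Y$ with $(u,\vec a)\models\varphi$.

Since $\vec a\in Y$, there is $u_0\in Y$ with $u_0\subset C$ such that $(u_0,\vec a)$ is defined. By Proposition~\ref{ind}, $(u_0,\vec a)\models\varphi$. By \eqref{inst}, some expansion $(u_0,\vec c)$ satisfies an instance $\bar\varphi$ of $\varphi$, given by terms $f_n$. By elementarity we can take $\vec c$ and $\langle f_n:n<\omega\rangle$ in $Y$. Then $\vec c\in B^\eta$, so $(u,\vec c)$ is defined and is an expansion of $(u,\vec a)$. By Proposition~\ref{ind} again, $(u,\vec c)\models\bar\varphi$. Lemma~\ref{trans} now shows that $\bigcup_nj_u(f_n)(\vec c^{\,*})\in X_0$ is a witness. This proves the claim.

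Let $X$ be the set of elements definable in $L_\beta(A)$ from $\kappa$, $\Omega$ and members of $X_0$. There is a surjection $\beta\times A\to L_\beta(A)$ definable from $\kappa$ and $\Omega$. In the Tarski--Vaught test we can choose the second argument in $X_0$ by the claim, and then minimize the first. So $X\prec L_\beta(A)$.

The claim also gives $X\cap A=X_0$, which proves (1). Looking at singletons, we get $X\cap\Omega=\bigcup_u(Y_u\cap\Omega)$. By Lemma~\ref{low}, $\theta=N_\theta\cap\Omega\in Y_{\{\theta\}}$ for $\theta\in U$, so $U\subset X$. The remaining assertions follow from Lemma~\ref{cut} and CH.
\end{proof}

\begin{rem}
Countability of the iterations is used in the quantifier step of Proposition~\ref{prod}, where each factor loses one degree of equivalence. By Corollary~\ref{cor}(3), our hypothesis cannot yield the analogous theorem one cardinal higher. Since $\omega_1\subset X$, the construction also does not give the principle $(\omega_3,\omega_2,\omega_1)\cc(\omega_2,\omega_1,\omega)$ of \cite{f,es}. We leave its strength open, as well as the exact strength of $(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$ within the remaining interval.
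\end{rem}

\section{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Q=S(\kappa,\Omega)$. It is ${<}\kappa$-closed and collapses every ordinal in $[\kappa,\Omega)$ to $\kappa$. It is $\Omega$-cc by the $\Delta$-system lemma, since $\delta^\kappa=\delta$. G\"odel pairing codes conditions by members of $A$ in a way that respects unions. In particular $Q\in L(A)$.

Given $h:\kappa\to\Omega$, any condition can be extended by $(\gamma+\nu,0)\mapsto h(\nu)$ for $\nu<\kappa$, where $\gamma$ is large. So $A\subset L[G]$ by genericity, and $A$ is the set of members of $[\Omega]^{\le\kappa}$ in $L[G]$ that lie in $V$. To use forcing over $L(A)$ we need only that $L[G]$ is an inner model of $L(A)[G]$ including $A$. It has the same cardinals $\le\kappa$ as $V$, and in it $\Omega=\kappa^+$.

Suppose $\kappa=\omega_2$. Then $L[G]$ satisfies CH. It satisfies $2^{\omega_1}=\omega_2$ because $\mathcal P(\omega_1)$ has size $<\Omega$ in $V[G]$. As $\bigcup G$ is coded by a subset of $\Omega=\kappa^+$, condensation gives $2^\mu=\mu^+$ in $L[G]$ for all cardinals $\mu\ge\kappa$.

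Now let $\kappa$ be arbitrary, and suppose $(\kappa^+,\kappa)\cc(\omega_2,\omega_1)$ fails in $L[G]$. Since $A\subset L[G]$, there are $q_0\in Q$ and a name $\dot f\in L(A)$ such that, over $L(A)$, $q_0$ forces the following:
\begin{quote}
$\dot f:\Omega^{<\omega}\to\Omega$, and no $x\in\check A$ with $|x|=|\check\omega_2|$ and $|x\cap\kappa|=|\check\omega_1|$ is closed under $\dot f$.
\end{quote}
Choose $\beta$ as in \S5 so that $L_\beta(A)$ is sufficiently elementary in $L(A)$, and take $X$ from Proposition~\ref{sub}. By elementarity we may assume $q_0,\dot f\in X$.

We determine the poset $Q\cap X$. Let $I_0=[\kappa,\theta_0)$, and let $I_i=[\sup_{k<i}\theta_k,\theta_i)$ for $0<i<\omega_2$. If $\cf i=\omega_1$, then $I_i\cap X=\emptyset$. For all other $i$ we have $I_i\in X$ by Proposition~\ref{sub}(1), and we put
$$Q_i=\{q\in Q\cap X:\dom q\subset I_i\times\kappa\}.$$
Each $Q_i$ is separative, atomless, countably closed and of size $\omega_1$. It therefore has a dense subset isomorphic to a dense subset of $\omega_1^{<\omega_1}$ (see \cite[\S14]{cu}).

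Let $q\in Q\cap X$, and let $d\in X\cap A$ be the projection of $\dom q$ to $\Omega$. Then $d\cap X$ meets only countably many $I_i$. Otherwise let $i$ be the supremum of the first $\omega_1$ such indices. As $\cf\theta_i>\kappa$, we would have $\sup(d\cap\theta_i)\in X\cap\theta_i$, contradicting Proposition~\ref{sub}(3). The union of the restrictions of $q$ to these countably many intervals belongs to $X$. It has the same elements in $X$ as $q$ does, so it equals $q$.

Conversely, a countable union of conditions from distinct $Q_i$ lies in $Q\cap X$. Thus $Q\cap X$ is the countable support product of the $Q_i$, and it shares a dense subset with $\Add(\omega_1,\omega_2)$.

Every cone of $\Add(\omega_1,\omega_2)$ is isomorphic to the whole poset. So FA gives a set $K\subset Q\cap X$ of pairwise compatible conditions that contains $q_0$ and meets every dense subset of $Q$ in $X$. Let $q^*=\bigcup K$. Then $|q^*|\le\kappa$ and
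$$\dom q^*\subset[\kappa,\Omega)\times\sup(X\cap\kappa).$$
Since $|X\cap\kappa|=\omega_1<\kappa$, we have $q^*\in Q$.

Let $x=X\cap\Omega$. Then $x\in A$, $|x|=\omega_2$ and $|x\cap\kappa|=\omega_1$, and $L(A)$ contains the witnessing bijections. For each $s\in x^{<\omega}$ some member of $K$ decides $\dot f(s)$, and the value lies in $X$. Hence $q^*\le q_0$ forces that $x$ is closed under $\dot f$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Force CH and then force with $\Add(\omega_1,\omega_3)$. These posets have size $<\lambda$, so $\lambda$ remains $(\lambda+\omega+2)$-strong. Theorem~\ref{main} with $\kappa=\omega_2$ gives (1).

An inner model with a strong cardinal yields a set model of ZFC with some $\lambda$ that is $(\lambda+\omega+2)$-strong. So does projective determinacy, which gives an inner model with a Woodin cardinal. By (1), each of these hypotheses implies that $T$ is consistent. Now (2) follows from the second incompleteness theorem, and (3) from Schindler's theorem.
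\end{proof}

\end{document}
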